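# Shortest Disjoint Paths and Disjoint-Paths Completion: A Dichotomy for Minor-Closed Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shortest Disjoint Paths asks for $k$ vertex-disjoint paths with prescribed ends and minimum total length. We determine the minor-closed graph classes on which its optimal solutions can be counted in fixed-parameter time. If a class excludes a shallow vortex grid, then an optimal solution can be found, and all optimal solutions counted, in $f(k)\cdot n^{O(1)}$ steps. This covers all surfaces, orientable or not, apex graphs and $K_7$-minor-free graphs. On every other minor-closed class, in particular on $K_8$-minor-free graphs, counting is #W[1]-hard. As an application, Planar Disjoint Paths Completion remains fixed-parameter tractable when arbitrarily many faces may be patched, on any surface. This answers a question of Adler, Kolliopoulos and Thilikos.

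**Keywords:** Disjoint Paths, Completion Problems, Graph Minors, Counting.

## 1 Introduction

A planner who must connect $k$ pairs of towns by routes that never meet usually wants to do so cheaply. The cost may be the total length of the routes, or the number of roads that have to be built. The second measure gives the Planar Disjoint Paths Completion problem of Adler, Kolliopoulos and Thilikos [1]: add as few edges as possible inside one face of a plane graph so that the pairs can be joined by disjoint paths. They bounded the optimum by a function of $k$ and deduced an $f(k)\cdot n^2$ algorithm. If edges may be added in arbitrarily many faces, no such bound holds, and they left open whether the problem is in FPT. This leads to the first measure of cost.

> **Shortest Disjoint Paths (SDP)**
>
> **Input:** An undirected graph $G$ with positive integer edge lengths, written in unary, and distinct terminals $s_1,t_1,\dots,s_k,t_k$.
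>
> **Parameter:** $k$.
>
> **Task:** A *solution* consists of $k$ vertex-disjoint paths, the $i$th joining $s_i$ to $t_i$. Compute the minimum total length of a solution. In **#SDP**, compute also the number of solutions of this length.

**Previous work.** Without lengths, the problem is in FPT by the theorem of Robertson and Seymour [27]. With lengths it is W[1]-hard [3, 19]. Björklund and Husfeldt [4] gave a randomized polynomial algorithm for $k=2$, and Zhao and Xiao [30] recently obtained time $n^{2^{O(k^2)}}$ in all graphs.

In planar graphs, faster algorithms were found for terminals in special positions on one or two faces [7, 9, 16] and for the grid [20]. Counting algorithms were given for such positions [9] and for two paths in cubic planar graphs [5]. Pilipczuk, Stamoulis and Włodarczyk [23] proved that the planar problem is in FPT when each path must itself be a shortest path. Włodarczyk and Zehavi [29] asked whether planar SDP is in FPT.

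**Basic concepts.** The *shallow vortex grid* $\mathscr S_t$ of Thilikos and Wiederrecht [28] is obtained from the Cartesian product of a cycle on $4t$ vertices and a path on $t$ vertices. One splits the first copy of the cycle into groups $a,b,c,d$ of four consecutive vertices and adds the edges $ac$ and $bd$ to each group. The graph $K_7$ is a minor of some $\mathscr S_t$, while $K_8$ is not [8, 28].

**Our results.** The main result is the following classification.

**Theorem 1.** *Let $\mathcal G$ be a minor-closed class.*

1. *If some shallow vortex grid is not in $\mathcal G$, then SDP and #SDP on $\mathcal G$ can be solved deterministically in $f(k)\cdot n^{O(1)}$ steps. Here $f$ is computable and the exponent depends only on $\mathcal G$.*
2. *Otherwise #SDP on $\mathcal G$ is #W[1]-hard, even with unit lengths. Moreover, an $f(k)\cdot n^{o(k)}$ algorithm for it would give one for counting $k$-cliques.*

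In the first case an optimal solution is found by deleting edges as long as the optimum stays the same. Thilikos and Wiederrecht [28] showed that the same classes separate the easy and hard cases of counting perfect matchings.

The core of the first part is an algorithm for surfaces. We state it for edges that also carry positive integer *multiplicities*, written in binary. A solution then counts as the product of the multiplicities of its edges.

**Theorem 2.** *On graphs of Euler genus at most $g$, #SDP with multiplicities can be solved in $f(k,g)\cdot n^{O(1)}$ steps, with an absolute exponent.*

The next theorem treats the three extensions proposed in [1]: many faces, higher genus, and crossings. A *region* is an open connected set disjoint from the embedded graph, given with the corners at which it touches vertices.

**Theorem 3.** *Let $G$ be embedded in a surface of Euler genus $g$, with $k$ terminal pairs and any number $b$ of disjoint regions. In $f(k,g)\cdot n^{O(1)}$ steps one can find, if it exists, a smallest set of edges that can be drawn in the regions without crossings so that the pairs can be joined by disjoint paths. If $\xi$ crossings are allowed, the time is $f(k,g,\xi)\cdot b^{\xi}\cdot n^{O(1)}$.*

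### 1.1 Proof strategy

**The combinatorial theorem.** Irrelevant-vertex arguments ignore lengths, but they leave a quantitative trace. A shortest solution cannot spend more inside a deep nest of cycles than the nest itself costs. These statements are linear inequalities. By ball growing, a fractional point either violates one of them or admits a short decomposition of the surface into simple pieces.

We use this alternative in the round-or-cut method of Carr et al. [6]. It yields a distribution over decompositions that is good on average for every shortest solution. A topological lemma replaces the distribution by one decomposition. Up to isotopy, every shortest solution crosses it only $f(k,g)\log n$ times.

**The algorithm.** A Pfaffian sums over all systems of disjoint cycles, weighting each cycle by the trace of an $\mathrm{SL}_2$ representation. These weights determine the isotopy class of the system. This idea comes from Kenyon's work on the double-dimer model [15]; see also [2].

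Recovering all classes would take $n^{O(k+g)}$ evaluations. The crossing bound controls everything except the twisting around the cutting curves. A full twist does not change which terminals are joined, and we deduce that it suffices to examine the Pfaffian near few roots of unity.

**The lower bound.** Planar networks perform linear algebra on $k$ paths, and a cross on the outer face introduces a sign. Together they can test any pair of vertices for adjacency. Curticapean and Xia [8] used crossings on the outer face to similar effect for perfect matchings.

## 2 Preliminaries

We write $f$ for a computable function of $k$ and $g$ that may change from line to line. *Efficiently* means in $f\cdot n^{O(1)}$ steps. We use that $(\log n)^{f}\le f'\cdot n$ for a suitable $f'$.

**Curves.** Surfaces are compact and may be non-orientable. A *multicurve* is a finite union of disjoint simple closed curves. The least number of crossings of multicurves isotopic to $\Lambda$ and $\Lambda'$ is denoted $i(\Lambda,\Lambda')$. It is attained when they bound no bigon [11].

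The lifts of a two-sided simple closed curve $\beta$ to the universal cover are the edges of a tree on which the fundamental group acts. The translation length of a closed curve $\gamma$ on this tree is the least number of crossings with $\beta$ in the homotopy class of $\gamma$.

A *decomposition* of a surface with Euler characteristic $\chi<0$ is a family of disjoint, pairwise non-isotopic, two-sided simple closed curves that contains the boundary components and cuts the surface into pairs of pants and Möbius bands. These are its *pieces*. A decomposition has $O(|\chi|)$ curves.

A *metric* is given by a graph drawn on the surface with non-negative edge weights. The length of a curve is the total weight of its crossings with this graph. For computations, we add edges of weight zero so that all faces are discs.

**Lemma 1.** *Let $\Pi$ be a connected surface with boundary and $\chi(\Pi)<0$, equipped with a metric. There is a computable $r=r(\chi(\Pi))$ such that, in time $r$ times a polynomial, one can find a decomposition whose curves consist of at most $r$ segments each. Every segment runs alongside part of $\partial\Pi$, or is part of a shortest path to $\partial\Pi$, or is a single crossing.*

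*Proof.* Grow a shortest-path forest from $\partial\Pi$. The tree–cotree construction [12] gives $1-\chi(\Pi)$ disjoint arcs that cut $\Pi$ into a disc. Each consists of two branches of the forest and one crossing. Up to homeomorphism there are finitely many surfaces with such a system of arcs for given $\chi$. Fix a decomposition for each of them, and push its curves close to the union of the arcs and the boundary. ∎

**Rerouting and structure.** We need two results from graph minor theory.

**Proposition 1** ([26]; computable bound in [22]). *There is a computable $\ell=\ell(k,g)\ge1$ with the following property. Suppose $G$ is embedded in a surface of Euler genus $g$, and $\ell$ disjoint cycles bound nested discs, the largest of which has no terminal in its interior. If a solution exists, then for each vertex $v$ in the interior of the smallest disc there is a solution avoiding $v$.*

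**Proposition 2** ([28]). *For every $t$ there is an $a$ with the following property. Given a graph with no $\mathscr S_t$ minor, one can compute in polynomial time a tree decomposition of adhesion at most $a$ in which every torso has Euler genus at most $a$ after deleting at most $a$ vertices.*

**Traces.** Let $\Sigma$ be a connected surface with non-empty boundary. For a closed curve $\gamma$, let $[\gamma]$ be the function $h\mapsto-\operatorname{tr}h(\gamma)$ on $\mathrm{Hom}(\pi_1\Sigma,\mathrm{SL}_2(\mathbb C))$. For a system of curves take the product. A contractible curve contributes the factor $-2$. If $D'$ and $D''$ are the two smoothings of a crossing of a system $D$, the identity $\operatorname{tr}A\operatorname{tr}B=\operatorname{tr}AB+\operatorname{tr}AB^{-1}$ gives
$$[D]=-[D']-[D''].\tag{1}$$

**Proposition 3** ([24, Theorem 3.1] with [25]). *Whether or not $\Sigma$ is orientable, the functions $[\Lambda]$ are linearly independent as $\Lambda$ ranges over the isotopy classes of multicurves without contractible components.*

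Let a simple graph be drawn on $\Sigma$. Given $h$, choose matrices $\Phi_{uv}=\Phi_{vu}^{-1}\in \mathrm{SL}_2$ on its edges whose product along each closed walk is conjugate to the value of $h$ on that walk. Give each edge a weight $a_e$. Let $Q$ be the block matrix with identity blocks on the diagonal and blocks $-a_{uv}\Phi_{uv}$ for the edges. Let $J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

**Proposition 4** (Dyson [10]; see [15]). *The matrix $JQ$ is skew-symmetric, and*
$$\operatorname{Pf}(JQ)=\sum_{\Lambda,D}\ [\Lambda](h)\prod_{e\in\Lambda}a_e\prod_{e\in D}(-a_e^2).$$
*The sum is over all unions $\Lambda$ of disjoint cycles and all matchings $D$ disjoint from $\Lambda$.*

**Modules.** Finally, we need an effective form of the Artin–Rees lemma.

**Proposition 5.** *Let $A=\mathbb C[z_1,\dots,z_s]^{m}$, and let $\mathcal V\subseteq A$ be a submodule generated in degree at most $d\ge1$. There is a computable $N_0\le(2dm)^{2^{O(s)}}$ such that $\mathcal V\cap\mathfrak m^{N_0+c}A\subseteq\mathfrak m^c\mathcal V$ for every maximal ideal $\mathfrak m$ and every $c\ge0$.*

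Indeed, translate $\mathfrak m$ to the origin. One may take for $N_0$ the largest order of an element of a standard basis for a local degree order. Such a basis is obtained by dehomogenizing a Gröbner basis of the module generated by the homogenized generators [17]. Its degrees are bounded as stated by [18].

## 3 Bounding the number of crossings

In this section and the next, $G$ is embedded in a closed surface of Euler genus $g$, and $k\ge1$. We double all lengths and subdivide. Then $G$ is simple, all edges have length 1, and no two terminals are adjacent. Shortest solutions are those with the fewest vertices.

For each $i$, attach a tube between a face at $s_i$ and a face at $t_i$, and draw a *special edge* $s_it_i$ along it. A curve around the tube that crosses only this edge is its *meridian*. Also remove an open disc from one face. Call the resulting surface $\Sigma$ and the resulting graph $G^+$. With the special edges, a solution becomes a multicurve with $k$ components.

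**Theorem 4.** *One can efficiently compute a decomposition $P$ of $\Sigma$ containing the meridians, weights $\omega:V(G)\to\mathbb N$ and a bound $B$, with $\omega$ and $B$ at most $f\cdot n^{O(1)}$, and an integer $M\le f\log n$, such that:*

- *(a) every shortest solution $L$ has $\omega(V(L))\le B$;*
- *(b) every union $\Lambda$ of disjoint cycles of $G^+$ with $\omega(V(\Lambda))\le B$ has $i(P,\Lambda)\le M$.*

### 3.1 Nests

A *nest* is a union $W$ of $\ell$ cycles as in Proposition 1. Let $I(W)$ be the set of vertices in the interior of its smallest disc. For $x\in[0,1]^{V(G)}$, consider the inequality
$$x(I(W))\le|V(W)|.\tag{2}$$

**Lemma 2.** *The indicator vector of a shortest solution $L$ satisfies (2) for every nest $W$.*

*Proof.* Apply Proposition 1 repeatedly to $L\cup W$, deleting the vertices of $I(W)$ one by one. We obtain a solution with at most $|V(L)|-|V(L)\cap I(W)|+|V(W)|$ vertices. This number is at least $|V(L)|$. ∎

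### 3.2 A short decomposition or a violated inequality

Each $x\in[0,1]^{V(G)}$ defines a metric on $\Sigma$. Replace each vertex $v$ by a small circle of weight $x_v/2$, and give each edge $uv$ of $G^+$ the weight $x_u+x_v$. The length $\operatorname{len}_x(P)$ of a multicurve $P$ is linear in $x$.

If $x$ is the indicator vector of a union $\Lambda$ of disjoint cycles, then
$$i(P,\Lambda)\le\operatorname{len}_x(P),\tag{3}$$
because inside each circle $\Lambda$ can be drawn to cross each arc of $P$ at most once.

**Lemma 3.** *There is an integer $M_0\le f\log n$ such that, given a rational $x$, one can efficiently find either a nest violating (2) or a decomposition $P$ containing the meridians with $\operatorname{len}_x(P)\le M_0$.*

*Proof.* Put $\rho=(4\ell+1)(\lceil\log_4n\rceil+2)$. We maintain a family $\Gamma$ of disjoint, two-sided, non-contractible curves of length $O(\rho)$. Initially it consists of $\partial\Sigma$ and the meridians. Suppose some face $z$ has distance greater than $\rho+2$ from $\Gamma$.

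*Case 1: some closed curve within distance $\rho+2$ of $z$ is non-contractible.* A shortest-path tree from $z$ gives such a curve that is simple and has length $O(\rho)$. Add it to $\Gamma$. If it is one-sided, add the boundary of a thin neighbourhood instead. Now $z$ is within distance $\rho+2$ of $\Gamma$, so this case occurs at most once per face.

*Case 2: all these curves are contractible.* We find a violated inequality. Let $U_r$ be the closure of the union of the faces within distance $r$ of $z$. Then $U_\rho$ lies in a disc disjoint from $\Gamma$.

Let $d(v)$ be the least distance from $z$ to a face incident with $v$. Every face at $v$ has distance at most $d(v)+x_v$. Hence each vertex $v$ on the frontier of $U_r$ satisfies
$$d(v)\le r<d(v)+x_v.\tag{4}$$
The interior of $U_r$ is connected, since shortest paths from $z$ to its faces pass only through vertices all of whose faces belong to $U_r$. So for $r\le\rho$ the outer frontier of $U_r$ is a cycle $C_r$. The disc it bounds misses the meridians and therefore has no terminal in its interior.

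Let $b(r)$ be the total $x$-weight of the vertices with $d(v)\le r$. Suppose $r+4\ell+1\le\rho$. Choose $\theta\in[0,4)$ uniformly, and let $W$ consist of the cycles $C_{r+1+4j+\theta}$ for $0\le j<\ell$. By (4) they are disjoint, so $W$ is a nest. Again by (4), a vertex $v$ lies on $W$ with probability at most $x_v/4$. Thus some $\theta$ gives
$$|V(W)|\le b(r+4\ell+1)/4,\qquad\text{while}\qquad x(I(W))\ge b(r).$$
Only polynomially many values of $\theta$ need to be tried.

Taking $r=0$ shows $b(4\ell+1)\ge1$. If none of these nests violates (2), then $b$ grows by a factor of at least 4 in each step of $4\ell+1$. This gives $b(\rho)>n$, which is impossible.

If Case 2 never occurs, then eventually every point is within distance $\rho+3$ of $\Gamma$. Cut along $\Gamma$ and apply Lemma 1 to each component of negative Euler characteristic. All new curves have length at most $f\rho$. Keep one curve from each isotopy class, retaining the initial ones. The result is a decomposition of length at most $f\rho$. ∎

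### 3.3 One decomposition for all solutions

**Lemma 4.** *Let $P_1,P_2,\dots$ be finitely many decompositions containing the meridians, and let $\alpha_j\ge0$ be rationals with sum 1. One can compute, in time $f$ times a polynomial in the size of these data, a decomposition $P$ containing the meridians such that for every multicurve $\Lambda$,*
$$i(P,\Lambda)\le f\cdot\sum_j\alpha_j\,i(P_j,\Lambda).$$

*Proof.* First remove all bigons between the $P_j$. Any arc entering an inclusion-minimal bigon passes from one side to the other. Exchanging the two sides therefore preserves all isotopy classes, keeps each $P_j$ a multicurve, and removes two crossings. It does not enlarge the drawing.

Let $\mu$ be the metric in which crossing $P_j$ costs $\alpha_j$. Delete the contractible components of $\Lambda$. By pushing $\Lambda$ across minimal bigons, we may assume that it bounds no bigon with any $P_j$. Then $\mu(\Lambda)=\sum_j\alpha_j\,i(P_j,\Lambda)$.

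Call an isotopy class *heavy* if the decompositions containing it have total weight greater than $1/2$. Two heavy classes occur in a common $P_j$, so their representatives in the drawing are disjoint. Choose one representative of each heavy class. These include the meridians and $\partial\Sigma$, and $\Lambda$ crosses each of them at most $2\mu(\Lambda)$ times.

Cut along these representatives. Apply Lemma 1, with the metric $\mu$, to every component $\Pi$ that is not a pair of pants or a Möbius band. This defines $P$. It remains to bound $i(\beta,\Lambda)$ for a new curve $\beta$ in such a component $\Pi$.

**Claim.** *Every closed curve $\gamma$ in $\Pi$ with $\mu(\gamma)<1/2$ can be homotoped off $\beta$.*

Assume $\gamma$ is non-contractible. The smallest essential subsurface into which it can be homotoped is unique up to isotopy. The curve $\gamma$ misses decompositions $P_j$ of total weight greater than $1/2$. For each of them, this subsurface is a piece of $P_j$ or an annulus around one of its curves. So its boundary curves are heavy. It is therefore an annulus around a heavy curve or a component other than $\Pi$. This proves the claim.

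Closed components of $\Lambda\cap\Pi$ of length at most $1/8$ contribute nothing to $i(\beta,\Lambda)$, by the claim. Cut the rest of $\Lambda\cap\Pi$ into at most $f\mu(\Lambda)$ arcs, each of length at most $1/8$ when crossings at its ends are not counted. It suffices to bound, summed over these arcs $\delta$, the number of lifts of $\beta$ that separate the ends of a lift $\tilde\delta$.

The segments of $\beta$ alongside $\partial\Pi$ can be drawn to meet $\Lambda$ only next to points of $\Lambda\cap\partial\Pi$. They contribute at most $f\mu(\Lambda)$ in total. Split each single-crossing segment at its crossing. Every remaining segment $R$ is then a shortest path in $\Pi$.

Suppose $\tilde\delta$ meets lifts of $R$ in three different separating lifts of $\beta$. These are three edges on a path of the tree of $\beta$. Orient the edges by a fixed transverse orientation of $\beta$. Two of the three point the same way along the path, so the deck transformation taking one lift of $R$ to the other has positive translation length.

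This transformation is represented by a subpath of $\delta$ followed by a subpath of $R$. Since $R$ is a shortest path, that loop has length at most $1/4$, which contradicts the claim. So each segment contributes at most two lifts per arc, and $i(\beta,\Lambda)\le f\mu(\Lambda)$. ∎

*Proof of Theorem 4.* Consider the following system over $x\in[0,1]^{V(G)}$. It contains all inequalities (2), and the inequality $\operatorname{len}_x(P)\ge M_0+1$ for each decomposition $P$ that Lemma 3 can return. Its coefficients are half-integers of size at most $f\cdot n^{O(1)}$. For every $x$, Lemma 3 finds a violated inequality. The ellipsoid method [14] therefore efficiently produces an infeasible subsystem.

Let $P_j$ be the decompositions in this subsystem. By linear programming duality we can compute $\alpha_j\ge0$ with sum 1 such that
$$\sum_j\alpha_j\operatorname{len}_x(P_j)\le M_0+1$$
for every $x$ in the cube that satisfies the nest inequalities of the subsystem. Write the left side as $\sum_v\psi(v)x_v$. Put $\omega(v)=\lceil n\psi(v)\rceil$ and $B=n(M_0+2)$. Lemma 2 gives (a).

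If $\omega(V(\Lambda))\le B$, then (3) gives $\sum_j\alpha_j\,i(P_j,\Lambda)\le M_0+2$. Lemma 4 now gives (b). ∎

## 4 The algorithm for surfaces

Let $c_1,\dots,c_s$ be the curves of the decomposition $P$ from Theorem 4, so $s=O(k+g)$. Let $\mathcal V$ be the complex span of the functions $[\Lambda]$ of multicurves with $i(c_i,\Lambda)\le M$ for all $i$.

For a multicurve without contractible components, put $p([\Lambda])=1$ if it has exactly $k$ components and their intersection numbers with the $k$ meridians form a permutation matrix. Otherwise put $p([\Lambda])=0$. By Proposition 3 this defines a linear functional $p$ on $\mathcal V$.

### 4.1 The generating function

Apply Proposition 4 to $G^+$, with indeterminates $X$ and $Y$. A special edge $uv$ has weight $Y^{\omega(u)+\omega(v)}$. Any other edge $uv$ has this weight multiplied by $X$ and by its multiplicity. Let $Z_j$ be the sum of the coefficients of $X^jY^b$ in the Pfaffian, over all $b\le2B$. We regard $Z_j$ as a function of the representation $h$.

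**Lemma 5.** *Each $Z_j$ belongs to $\mathcal V$. If there is no solution, then $p(Z_j)=0$ for all $j$. Otherwise the least $j$ with $p(Z_j)\ne0$ is the optimum, and $p(Z_j)$ is the number of shortest solutions.*

*Proof.* Membership in $\mathcal V$ follows from Theorem 4(b). A term $(\Lambda,D)$ has $p([\Lambda])\neq0$ exactly when $\Lambda$ consists of a solution, closed by the special edges, and some contractible cycles. Those cycles and the edges of $D$ increase the degree in $X$. So the terms of least degree are the shortest solutions themselves, each with its multiplicity. All of them are included, by Theorem 4(a). ∎

It remains to compute $p(Z_j)$ from few evaluations of $Z_j$.

### 4.2 Twisting

Put $z_i=[c_i]$ and $\mathcal R=\mathbb C[z_1,\dots,z_s]$. Consider a multicurve drawn with $m_i$ crossings on $c_i$. If one of its arcs in a piece is parallel to the boundary of that piece, then an isotopy removes crossings. If there is no such arc and no contractible component, call the drawing *standard*.

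In a pair of pants or a Möbius band, a system of essential arcs is determined by its number of ends on each boundary curve. So a standard drawing is described by its Dehn–Thurston parameters:

- the numbers $m_i$;
- for $m_i>0$, the shift $t_i\in\mathbb Z$ with which the strands on the two sides of $c_i$ are joined;
- for $m_i=0$, the number $t_i\ge0$ of components parallel to $c_i$;
- the set of Möbius bands whose core is a component.

For any drawing $\Lambda$ with $m_i>0$, let $\tau\Lambda$ be obtained by shifting the strands at $c_i$ by one position. Then $\tau^{m_i}$ is the Dehn twist along $c_i$.

Resolve the $m_i$ crossings of $c_i$ with $\Lambda$ by (1). The two uniform choices of smoothings give $\tau\Lambda$ and $\tau^{-1}\Lambda$. Every other choice leaves fewer strands passing through a collar of $c_i$. Hence
$$z_i[\Lambda]=(-1)^{m_i}\big([\tau\Lambda]+[\tau^{-1}\Lambda]\big)+(\text{drawings with smaller }m_i\text{ and no larger }m_j).\tag{5}$$
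If $m_i=0$, multiplication by $z_i$ adds a parallel component. In particular, $\mathcal V$ is an $\mathcal R$-module.

Let $T_m$ be the polynomial with $T_m(\tau+\tau^{-1})=\tau^m+\tau^{-m}$, and put
$$q(z)=z\prod_{m=1}^{M}\big(T_m(z)^2-4\big).$$

**Lemma 6.**

- *(a) The module $\mathcal V$ is generated by the standard drawings with all $m_i\le M$ and $t_i\in\{0,1\}$.*
- *(b) If $q'$ is a polynomial of degree $d\ge1$, then $\mathcal V$ is spanned by $\sum_iq'(z_i)\mathcal V$ together with the standard drawings with all $m_i\le M$ and $0\le t_i\le2d$.*
- *(c) The functional $p$ vanishes on $q(z_i)\mathcal V$ for each $i$.*

*Proof.* For (a) and (b), use (5) and induction on $\sum_im_i$. The ring $\mathbb C[\tau^{\pm1}]$ is generated by $1$ and $\tau$ as a module over $\mathbb C[\tau+\tau^{-1}]$. Modulo a polynomial of degree $d$ in $\tau+\tau^{-1}$, it is spanned by $1,\dots,\tau^{2d-1}$. The case $m_i=0$ is immediate.

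For (c), let $T$ be the Dehn twist along $c_i$. Let $\mathcal J\subseteq\mathcal V$ be spanned by the differences $[T\Lambda]-[\Lambda]$ and by the products $z_i[\Lambda]$ with $\Lambda$ disjoint from $c_i$.

The twist fixes every meridian up to isotopy, so it preserves $p$. A component parallel to $c_i$ meets no meridian. Hence $p(\mathcal J)=0$. Moreover $z_i\mathcal J\subseteq\mathcal J$, since $T$ fixes $z_i$.

Let $\mathcal V_m$ be spanned by the drawings in $\mathcal V$ with $m_i\le m$. It is closed under multiplication by $z_i$. By (5), for a drawing with $m_i=m>0$,
$$\big(T_m(z_i)^2-4\big)[\Lambda]\equiv[T^2\Lambda]-2[\Lambda]+[T^{-2}\Lambda]\pmod{\mathcal V_{m-1}}.$$
So this factor maps $\mathcal V_m$ into $\mathcal V_{m-1}+\mathcal J$. Finally $z_i\mathcal V_0\subseteq\mathcal J$. Applying the factors in decreasing order of $m$ gives $q(z_i)\mathcal V\subseteq\mathcal J$. ∎

### 4.3 Testing near roots of unity

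We now choose explicit representations. Put a base point on each $c_i$, and assign to the loop $c_i$ the matrix $\operatorname{diag}(\lambda_i^2,\lambda_i^{-2})$, where $\lambda_i$ is a variable. In a Möbius band bounded by $c_i$, assign $\operatorname{diag}(\lambda_i,\lambda_i^{-1})$ to the loop whose square is $c_i$.

In a pair of pants, choose a base point and join it by arcs to the three boundary base points. The three resulting loops, suitably oriented, have product 1. Let $a^{\pm1},b^{\pm1},c^{\pm1}$ be their prescribed eigenvalues. Assign to them $A_1$, $A_2$ and $(A_1A_2)^{-1}$, where
$$A_1=\begin{pmatrix}a&1\\0&a^{-1}\end{pmatrix},\qquad A_2=\begin{pmatrix}b&0\\ c+c^{-1}-ab-(ab)^{-1}&b^{-1}\end{pmatrix}.$$
Each of the three matrices is diagonalized by an element of $\mathrm{SL}_2(\mathbb Q(\lambda))$. Assign to the corresponding arc this element times $\operatorname{diag}(u,u^{-1})$, with a new variable $u$ for each arc. Let $\delta(\lambda)$ be a common denominator of all these matrices. It has degree $O(s)$.

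A generic representation is conjugate to a member of this family. To see this, first diagonalize it on each $c_i$. On a pair of pants it is irreducible, and so is determined up to conjugacy by the three boundary traces. The remaining freedom at each arc is a diagonal matrix. Since $\pi_1\Sigma$ is free, its variety of representations is irreducible. Hence an element of $\mathcal V$ that vanishes on the family is zero.

Each generator in Lemma 6(a) is represented by words of total length $O(sM)$ in these loops and arcs. Take $\Delta=\delta^{O(sM)}$ clearing all their denominators. Multiplication by $\Delta$ then embeds $\mathcal V$ in the module $A$ of Laurent polynomials in $\lambda$ and $u$ whose degree in each $u$ is $O(sM)$.

Since $z_i=-(\lambda_i^2+\lambda_i^{-2})$, the module $A$ is free over $\mathcal R$, of rank $(sM)^{O(s)}$. The generators of $\Delta\mathcal V$ have degree $(sM)^{O(1)}$.

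Let $\mathcal Z$ be the set of points $\lambda$ with $q(z_i)=0$ for all $i$. Their coordinates are roots of unity of order at most $8M$. For $v\in\mathcal V$, let $E_N(v)$ list the Taylor coefficients of $\Delta v$ of order less than $N$ in $\lambda$, at every point of $\mathcal Z$ and for every monomial in $u$.

**Lemma 7.** *There is a computable $N\le(M+2)^{f}$ such that $E_N(v)=0$ implies $p(v)=0$.*

*Proof.* Let $N_0$ be given by Proposition 5 for $\Delta\mathcal V\subseteq A$. Put $c=s\deg q$ and $N=(s+1)(N_0+c)$.

Let $\mathfrak m$ be a maximal ideal of $\mathcal R$ containing all $q(z_i)$. Each map $\lambda_i\mapsto z_i$ has ramification index at most two. So $E_N(v)=0$ implies $\Delta v\in\mathfrak m^{N_0+c}A$, and hence $v\in\mathfrak m^c\mathcal V$.

Locally at $\mathfrak m$, the ideal $\mathfrak m^c$ is contained in $(q(z_1),\dots,q(z_s))$. At every other maximal ideal some $q(z_i)$ is a unit. Thus $v$ belongs to $\sum_iq(z_i)\mathcal V$ locally everywhere, and therefore globally. Now apply Lemma 6(c). ∎

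*Proof of Theorem 2.* Compute an embedding, and then $P$, $\omega$, $B$ and $M$. The map $E_N$ vanishes on $q(z_i)^N\mathcal V$. By Lemma 6(b), its image is spanned by the images of the standard drawings with $m_i\le M$ and $0\le t_i\le2N\deg q$. There are $(M+2)^f$ of these, and their values under $E_N$ and $p$ can be computed directly.

Write $E_N(Z_j)$ as a linear combination of their images. By Lemma 7, $p(Z_j)$ is the same combination of their values under $p$. Lemma 5 then gives the answer.

It remains to compute $E_N(Z_j)$. Homotope each edge of $G^+$ to a word of length $f\cdot n^{O(1)}$ in the chosen loops and arcs. This gives the matrices $\Phi_{uv}$. Substitute positive integers for the variables $u$, from a grid of side $O(sM)$. This suffices to interpolate in $u$.

For $\zeta\in\mathcal Z$, substitute $\lambda=\zeta+\varepsilon w$, where $w$ ranges over an integer grid of side $N+\deg\delta+1$. Skip those $w$ for which $\delta$ vanishes on the whole line. The coefficient of $\varepsilon^d$ in $\Delta Z_j$ is its Taylor form of degree $d$, evaluated at $w$.

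These values determine the forms of degree less than $N$. Indeed, suppose such a form vanishes at every retained $w$. Its product with the lowest Taylor form of $\delta$ at $\zeta$ vanishes on the whole grid, so the form is zero.

Each substitution requires one Pfaffian, whose entries are polynomials in $X,Y$ and rational functions of the single variable $\varepsilon$. The coefficient field $\mathbb Q(\zeta)$ has degree at most $(8M)^s$. All degrees and bit sizes are at most $(M+2)^f\cdot n^{O(1)}$, so elimination and interpolation compute the Pfaffian within a bound of the same form.

There are $(M+2)^f$ substitutions. Since $M\le f\log n$, the total time is $f\cdot n^{O(1)}$. ∎

## 5 Excluding a shallow vortex grid

We prove Theorem 1(1). In this section the constants may depend on the class $\mathcal G$.

**Lemma 8.** *In Proposition 2, after increasing $a$, we may assume the following for every node $t$ with deleted set $A_t$. Every adhesion set at $t$ has at most three vertices outside $A_t$.*

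*Proof.* Embed the torso minus $A_t$. While it has a non-contractible triangle, move the vertices of the triangle to $A_t$, cut the surface along it, and cap the holes with discs. Each step lowers the total genus or splits a surface into two of positive genus. So there are $O(a)$ steps.

Decompose the remaining graph along separating cliques of size at most three, and add $A_t$ to every new bag. Each old adhesion set is a clique of the torso, so it lies in one of the new bags.

A $K_4$ whose triangles are all contractible lies in a disc. Any further vertex is separated from one of its vertices by one of its triangles. Hence a part with no small separating clique either contains no $K_4$ or is a $K_4$. In the latter case, add its vertices to the deleted set. In the former, adhesion sets have at most three vertices outside the deleted set, because they are cliques. ∎

*Proof of Theorem 1(1).* Root the decomposition. Let $\sigma_t$ be the adhesion set between $t$ and its parent, and add it to $A_t$. Let $G_t$ be induced by the bags in the subtree at $t$, without the edges inside $\sigma_t$.

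Consider unions $F$ of disjoint non-trivial paths in $G_t$ such that every terminal of $G_t-\sigma_t$ is an end, and every other end lies in $\sigma_t$. The *state* of $F$ records the degrees of the vertices of $\sigma_t$ and the pairing of the ends. For every state we compute the least length of such an $F$ and the number attaining it. The table at the root contains the answer.

Fix $t$ and a state, and assume the tables of the children are known. Call a child $c$ *special* for $F$ if $G_c-\sigma_c$ contains a terminal, or if $F$ has an edge of $G_c$ incident with $A_t$. There are at most $2k+2|A_t|$ special children. We enumerate:

- the special children and their states;
- the edges of $F$ within the bag of $t$ that meet $A_t$;
- the pairing of the ends of the rest $F'$ of $F$.

There are $f(k)\cdot n^{O(1)}$ choices, and they partition the candidates $F$. The first two items determine the $O(k)$ ends of $F'$. They also determine the vertices it must avoid, namely $A_t$ and the vertices whose degree is already complete. We keep the choices that create no cycle and produce the required state.

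Let $c$ be a non-special child. For each two vertices $v,w\in\sigma_c\setminus A_t$, add a virtual edge $vw$. Its length and multiplicity are the length and number of shortest $v$–$w$ paths in $G_c$ that avoid the rest of $\sigma_c$. These numbers are in the table of $c$.

The virtual edges and the edges of the bag, with the forbidden vertices deleted, form a graph of bounded genus. Apply Theorem 2 to this graph and the chosen pairing.

This counts the shortest choices of $F'$ correctly. By Lemma 8, a solution uses at most two virtual edges of one child, and if it uses two they are consecutive on one path. If chosen realizations of these two edges meet internally, a shortcut gives a strictly shorter valid $F'$. So every realization of a shortest virtual solution is valid and shortest. Conversely, cut a shortest $F'$ at the adhesion vertices. Each part inside a child is a shortest path of its kind, since otherwise replacing it and shortcutting would shorten $F'$.

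For each enumerated choice, lengths add and counts multiply. We take the minimum length over all choices and add the counts attaining it. ∎

## 6 The lower bound

*Proof of Theorem 1(2).* Let $H$ be a graph with vertex classes $V_1,\dots,V_k$, where $k\ge2$. We count its independent sets with one vertex in each class. This is equivalent to counting $k$-cliques, with the same $k$, and is #W[1]-hard [13].

**Layered networks.** Take one horizontal *wire* for each vertex of $H$, with each class consecutive, and one more wire $*$. Number the wires from the top. The network is a sequence of layers, each with one vertex per wire. Consecutive layers are joined by a *stage* of weighted edges.

A system of $k$ disjoint left-to-right paths occupies a $k$-set of wires in each layer. So each stage defines a linear operator on the space with a basis vector $e_S$ for each $k$-set $S$. We identify this space with the $k$th exterior power of the space with one basis vector per wire. There are two kinds of stages.

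A *planar stage* has an edge for each non-zero entry of a matrix $C$. This matrix is either diagonal with entries in $\{0,\pm1,2\}$, or the identity with one extra entry $\pm1$ next to the diagonal. Disjoint paths through the stage keep their order, so its operator is $\bigwedge^kC$. An adjacent transposition is a product of four such matrices. Thus polynomially many planar stages realize any permutation matrix, and any operation adding one wire to another.

A *cross* exchanges wires 1 and 2 by two crossing edges and continues all other wires, with all weights 1. Its operator differs from the exterior power of the transposition only by the sign $-1$ on the sets containing both 1 and 2. Combining a cross with planar stages, we can realize, for any two wires $u,w$, the operator
$$O_{uw}\,e_S=\begin{cases}-e_S&\text{if }u,w\in S,\\ e_S&\text{otherwise.}\end{cases}$$

**Testing an edge.** For an edge $uv$ of $H$, apply the following in order:

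1. the map $e_v\mapsto e_v+e_*$, fixing the other wires;
2. the operator $O_{u*}$;
3. the map sending $e_v$ and $e_*$ to $e_v$, and doubling every other wire.

Let $*\notin S$. If $v\notin S$, then $e_S$ is multiplied by $2^k$. If $v\in S$, the first step produces two terms. The third step sends each of them to $2^{k-1}e_S$, and the second step gives them opposite signs exactly when $u\in S$. So $e_S$ is multiplied by 0 if $u,v\in S$, and by $2^k$ otherwise.

Concatenate these networks for all edges of $H$. Join $s_i$ to the wires of $V_i$ in the first layer, and $t_i$ to those in the last layer. The total weight of all disjoint left-to-right systems, with any pairing, is $2^{k|E(H)|}$ times the required count.

The order of the paths changes only when the two highest paths use the same cross. So just two pairings can occur: the identity, and the one exchanging $t_1$ and $t_2$.

**Removing the weights.** In each planar stage, replace an edge of weight $1$, $2$ or $-1$ by one, two or $r$ parallel paths of length two, respectively. The total weight becomes a polynomial in $r$ of polynomial degree. We interpolate it from positive integers and evaluate it at $-1$.

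Every edge now advances by one unit from left to right. Hence the left-to-right solutions all have the same length, and every other solution is longer. Two calls to #SDP per value of $r$ give the counts we need. If a call reports a larger optimum, or no solution, the corresponding count is zero.

**Membership in the class.** Delete the two crossing edges of every cross. The remaining graph is drawn in a disc, with the four ends of each cross consecutive on the boundary. Their order is: upper left, lower left, lower right, upper right. The deleted edges join the first to the third and the second to the fourth. Different crosses have disjoint ends, as planar stages lie between them.

A graph drawn in a disc is a minor of a sufficiently large cylindrical grid, with its boundary vertices represented in order at consecutive vertices of the first cycle. So our graph is a minor of some $\mathscr S_t$ and belongs to $\mathcal G$. The reduction takes polynomial time and preserves $k$. ∎

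## 7 Completions

**Lemma 9.** *Let $\Pi$ be a connected surface of Euler genus $g$ with $b\ge1$ boundary components and $m$ marked boundary points. In polynomial time one can construct a graph embedded in $\Pi$, called a mesh, with the following property. Every system of disjoint arcs between marked points can be replaced by disjoint paths of the mesh with the same ends.*

*Proof.* Cut $\Pi$ into a disc by $O(g+b)$ arcs. By the theorem of Matoušek, Sedgwick, Tancer and Wagner [21], a homeomorphism fixing the boundary pointwise makes any given system cross these arcs $O((m+g+b)^4)$ times. Put that many vertices on each cutting arc. Fill the disc with a grid large enough to realize every non-crossing partial matching of these vertices and the marked points. ∎

*Proof of Theorem 3.* Put a mesh in every region, with two marked points at each corner. Join both points to the vertex at that corner by *entry edges*. Give the entry edges a length $K$ greater than the number of vertices, and all other edges length 1. The new graph is embedded in the same surface.

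A minimum completion has at most two new edges at each vertex. By Lemma 9, it gives a solution using two entry edges per new edge. Conversely, the passages of a solution through the meshes are disjoint curves and can be drawn as new edges. So a shortest solution gives a minimum completion, and Theorem 2 applies.

The paper [1] also allows $j>1$ pairs to share a terminal. Replace such a terminal by a meshed disc with $j$ holes, each carrying one new terminal. Add a common, dominating length to every edge entering the disc. Then the optimum uses exactly $j$ of these edges at every such terminal whenever the original instance is feasible. Such solutions correspond to solutions of the original instance.

To allow $\xi$ crossings, try all assignments of the crossings to regions. Before constructing the mesh, make a small hole for each crossing, with four marked points on it. Join opposite points by two edges drawn through a new crosscap. The genus grows by $\xi$, and the same argument applies. ∎

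## 8 Further extensions and open problems

The dichotomy is complete for counting. For finding a single optimal solution we have proved only the positive half. Our reduction relies on cancellation and does not give hardness of optimization. We do not know whether SDP is in FPT on every proper minor-closed class.

The algorithm needs lengths in unary. Rounding turns it into a $(1+\varepsilon)$-approximation in time $f(k)\cdot(n/\varepsilon)^{O(1)}$ for lengths in binary, but an exact fixed-parameter algorithm for that case would need another method.

We have not optimized $f$ or the exponent of $n$. In particular, we do not know whether the quadratic time of [1] can be attained for arbitrarily many faces. We also do not know whether the factor $b^\xi$ in Theorem 3 can be removed.
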